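\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hG}{h_{\mathcal{G}}}

\title[Planarity and Measures of Maximal Entropy]{Planarity, Forbidden Words and Measures of Maximal Entropy for Surface Maps and Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
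We prove that if an injective piecewise continuous surface map has connected cylinders, then the entropy of generating forbidden words of its coding is at most three quarters of the topological entropy. When the latter is positive, the coding has finitely many ergodic measures of maximal entropy, and exactly one if the map is a mixing homeomorphism of the sphere. In particular, every Bunimovich stadium has a unique measure of maximal entropy, which is Bernoulli. Existence and finiteness also hold, in positive entropy, for semi-dispersing billiards with arbitrary corners and cusps and for injective piecewise affine maps of the plane.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and main results}
Hofbauer~\cite{Ho} showed that a piecewise monotone interval map with positive entropy has finitely many ergodic measures of maximal entropy (MMEs). In dimension two, this is known for $C^\infty$ diffeomorphisms~\cite{BCS} and for piecewise affine homeomorphisms~\cite{Bu09}. Billiards are less well understood. For dispersing tables with smooth scatterers and finite horizon, the MME exists and is unique~\cite{BD,CD}. We know of no corresponding result for the Bunimovich stadium, or for tables with corners or cusps.

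Buzzi's subshifts of quasi-finite type~\cite{Bu05} reduce problems of this kind to counting words. Wu and Zhang~\cite{WZ} recently found that a weaker counting condition suffices. Let $\hG(\Sigma)$ be the infimum of the exponential growth rates of the lists of forbidden words that define a subshift $\Sigma$. They proved that $\hG(\Sigma)<\htop(\Sigma)$ leaves only finitely many ergodic MMEs, and applied this to power-free subshifts. Their theorem suggests a geometric problem.

\begin{question}
Which surface maps have a coding with $\hG<\htop$? Do the classical chaotic billiards have one?
\end{question}

We show that a single topological property produces the gap. A \emph{piecewise homeomorphism} of a surface $S$ consists of finitely many disjoint open sets $P_a\subseteq S$ $(a\in\cA)$, each homeomorphic to the plane, and a continuous injective map $T:\bigcup_aP_a\to S$. The \emph{cell} of a word $w=w_0\cdots w_{n-1}$ is
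\[
 C(w)=\{z:\ T^kz\in P_{w_k}\text{ for }0\le k<n\}.
\]
The \emph{coding} $\Sigma\subseteq\cA^\Z$ consists of the sequences all of whose factors have nonempty cells. We say that $T$ \emph{has connected cells} if every nonempty cell is connected.

\begin{theorem}\label{thm:gap}
Let $T$ be a piecewise homeomorphism with connected cells and $\htop(\Sigma)>0$. Then
\[
 \hG(\Sigma)\le\tfrac34\,\htop(\Sigma).
\]
Consequently, $\Sigma$ has finitely many ergodic MMEs, each Bernoulli up to a finite period. For each of them, almost every sequence is the itinerary of an orbit of $T$.
\end{theorem}

\begin{theorem}\label{thm:unique}
Suppose in addition that $T$ is the restriction of a topologically mixing homeomorphism of the sphere, and that $\bigcup_aP_a$ is dense. Then $\Sigma$ has a unique MME, and it is Bernoulli.
\end{theorem}

Neither theorem assumes smoothness, expansion, distortion control or a bound on the complexity of the singularities. In the applications, an MME of a map is an invariant Borel probability measure whose entropy is the supremum over all such measures.

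\begin{theorem}\label{thm:stadium}
The billiard map of every Bunimovich stadium has a unique MME, and it is Bernoulli.
\end{theorem}

\begin{theorem}\label{thm:finite}
Let $T$ be one of the following maps, restricted to the orbits that avoid its singularities:
\begin{enumerate}
\item[(i)] an injective, possibly discontinuous, map that is affine on each of finitely many disjoint bounded open convex polygons in the plane;
\item[(ii)] the billiard map of a semi-dispersing table in the plane, or in a flat torus with bounded free paths, where flat walls, corners and cusps are allowed.
\end{enumerate}
If some invariant probability measure has positive entropy, then $T$ has an MME. It has only finitely many ergodic ones, each Bernoulli up to a finite period.
\end{theorem}

\subsection{Related work}
For smooth surface diffeomorphisms, Sarig~\cite{Sa} constructed countable Markov models. Buzzi, Crovisier, and Sarig~\cite{BCS} used them to prove finiteness, and uniqueness under transitivity. Lima and Matheus~\cite{LM} extended such models to maps with discontinuities, including Bunimovich billiards. Their models describe adapted measures, that is, measures which do not concentrate too much near the singularities.

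Baladi and Demers~\cite{BD} constructed the unique MME of a finite horizon Sinai billiard under a sparse recurrence condition, which Climenhaga and Day~\cite{CD} removed. Demers~\cite{De} treated piecewise uniformly hyperbolic maps under a complexity condition. Theorem~\ref{thm:finite}(ii) covers many more tables than~\cite{BD,CD}, but asserts only existence and finiteness. Theorem~\ref{thm:finite}(i) removes the continuity assumption in the theorem of Buzzi~\cite{Bu09}, for measures that avoid the edges.

The stadium was proved chaotic by Bunimovich~\cite{Bun}. B\"acker and Chernov~\cite{BC} constructed finite generating partitions for it and for other billiards, and our partitions are of the same kind. Its topological entropy was estimated in~\cite{MZ,CT}. The growth of forbidden words for planar maps was studied numerically and heuristically by D'Alessandro and Politi~\cite{DP}.

\subsection{Proof strategy}
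Split a minimal forbidden word into a past and a future. The corresponding cells are disjoint, but deleting the two outer letters gives a connected cell that meets both. Three pasts and three futures related in this way would draw $K_{3,3}$ in the plane. Thus minimal forbidden words are the edges of $K_{3,3}$-free graphs, and the counting argument of K\H{o}v\'ari, S\'os, and Tur\'an~\cite{KST} gives the gap. A second planar count shows that typical cells stay away from the singularities (Section~\ref{sec:piecewise}).

For uniqueness, we adapt the quadrilateral argument of~\cite{BCS}, with continua in place of stable and unstable manifolds. It joins typical pasts of one MME to typical futures of another. A variant of the block exchange of~\cite{WZ} then shows that the two measures coincide (Section~\ref{sec:mixing}).

For billiards, the main task is to check that cells are connected. This is a finite-difference form of the usual invariance of cones~\cite{Wo,CM} (Section~\ref{sec:applications}). All four theorems rely on the results of the preprint~\cite{WZ} stated in Lemma~\ref{lem:WZ}.

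\section{Preliminaries}

We write $\sigma$ for the shift, $x_{[i,j)}=x_i\cdots x_{j-1}$, and $\cL(\Sigma,n)$ for the words of length $n$ occurring in $\Sigma$. For a set $\cF$ of words, $\cF_n$ is the subset of words of length $n$. The \emph{growth rate} of $\cF$ is $\limsup\frac1n\log\#\cF_n$. The set $\cF$ \emph{generates} $\Sigma$ if $\Sigma$ is the set of sequences with no factor in $\cF$, and $\hG(\Sigma)$ is the infimum of the growth rates of generating sets.

An invariant measure is \emph{Bernoulli up to a finite period} if, for some $p\geq1$, the space splits modulo zero into $p$ cyclically permuted sets, on each of which the $p$th iterate is Bernoulli for the normalized measure. We call these normalized measures the \emph{cyclic components}.

A set $\cB$ of words \emph{covers $x$ at scale $K$} if $x_{[i,j)}\in\cB$ for some $i\le0<j$ with $j-i\ge K$.

\begin{lemma}[Wu and Zhang~\cite{WZ}]\label{lem:WZ}
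Let $\Sigma$ be a subshift with $h=\htop(\Sigma)>0$.
\begin{enumerate}
\item[(i)] For $0<t<h$ and $\delta>0$, the following holds for all large $K$. If $\#\cB_n\le e^{tn}$ for all $n\ge K$, then every ergodic MME gives mass at most $\delta$ to the sequences covered by $\cB$ at scale $K$.
\end{enumerate}
If $\hG(\Sigma)<h$, then the following also hold.
\begin{enumerate}
\item[(ii)] There are finitely many ergodic MMEs, each Bernoulli up to a finite period.
\item[(iii)] Let $u,v$ be words of length $n$, and let $\Phi$ replace $x_{[0,n)}=u$ by $v$. If $B$ is a Borel subset of $\{x\in\Sigma:x_{[0,n)}=u,\ \Phi x\in\Sigma\}$, then $\mu(\Phi B)=\mu(B)$ for every MME $\mu$.
\item[(iv)] The product subshift satisfies $\hG(\Sigma\times\Sigma)<2h$.
\item[(v)] For every ergodic MME $\mu$, the pairs $(x,\tilde x)$ such that both $x_{(-\infty,0)}\tilde x_{[0,\infty)}$ and $\tilde x_{(-\infty,0)}x_{[0,\infty)}$ lie in $\Sigma$ have positive $\mu\times\mu$-measure.
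\end{enumerate}
\end{lemma}

These are, in order, Lemma~4, the main theorem, Lemma~5, Proposition~1 and Claim~6.2 of~\cite{WZ}. By (i), if $\cB$ has growth rate less than $h$, then for every ergodic MME almost every sequence is covered by $\cB$ at only finitely many scales.

Now let $T$ be a piecewise homeomorphism with nonempty coding $\Sigma$, and put $h=\htop(\Sigma)$. Let $\cW$ be the set of words with nonempty cell, and let $N_n=\#\cW_n$, with $N_0=1$. Then
\begin{equation}\label{eq:growth}
 \lim_{n\to\infty}\tfrac1n\log N_n=h.
\end{equation}
Indeed, $N_n\ge\#\cL(\Sigma,n)$. Conversely, fix $k$. By compactness there is $R$ such that, in any word of $\cW$, each factor of length $k$ at distance at least $R$ from both ends occurs in $\Sigma$. Hence $N_n\le(\#\cA)^{2R+k}\,\#\cL(\Sigma,k)^{n/k}$.

For a letter $c$ and words $u,v$, define subsets of $P_c$ by
\[
 U_c(u)=T^{|u|}C(uc),\qquad V_c(v)=C(cv).
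\]
They are open by invariance of domain, and $U_c(u)\cap V_c(v)=T^{|u|}C(ucv)$. If $T$ has connected cells, all these sets are connected or empty. Distinct words $v$ of the same length give disjoint sets $V_c(v)$. The same is true for $U_c(u)$, because $T$ is injective.

Finally, let $X$ be the set of points with a two-sided orbit in $\bigcup_aP_a$, and let $\pi:X\to\Sigma$ be the itinerary map. For $x\in\Sigma$ put $C_n(x)=T^nC(x_{[-n,n]})$. A \emph{continuum} is a nonempty compact connected set.

\section{The piecewise continuous case}\label{sec:piecewise}

In this section $T$ has connected cells and $h>0$. Let $\cF$ be the set of words outside $\cW$ all of whose proper factors lie in $\cW$. This set generates $\Sigma$.

\begin{lemma}\label{lem:forbidden}
For all $k,l\ge0$, we have $\#\cF_{k+l+3}\le(\#\cA)^3\,(N_k^3+2N_l)$.
\end{lemma}

\begin{proof}
Fix letters $a,b,c$ and identify $P_c$ with the plane. Join $u\in\cW_k$ to $v\in\cW_l$ by an edge when $aucvb\in\cF$. For such an edge,
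\begin{equation}\label{eq:edge}
 U_c(au)\cap V_c(v)\ne\varnothing,\quad U_c(u)\cap V_c(vb)\ne\varnothing,\quad U_c(au)\cap V_c(vb)=\varnothing.
\end{equation}
We claim that this bipartite graph contains no $K_{3,3}$. Suppose that $u_1,u_2,u_3$ are all joined to $v_1,v_2,v_3$, and put
\[
 A_i=U_c(au_i),\qquad B_j=V_c(v_jb),\qquad D_{ij}=U_c(u_i)\cap V_c(v_j).
\]
These sets are open and connected. By~\eqref{eq:edge}, the six sets $A_i,B_j$ are pairwise disjoint, and $D_{ij}$ meets $A_i$ and $B_j$. Since $A_i\subseteq U_c(u_i)$ and $B_j\subseteq V_c(v_j)$, the set $D_{ij}$ meets none of the other four. The nine sets $D_{ij}$ are pairwise disjoint.

Choose a finite polygonal tree in $A_i$ meeting $D_{i1},D_{i2},D_{i3}$, and one in $B_j$ meeting $D_{1j},D_{2j},D_{3j}$. In $D_{ij}$, choose a polygonal arc from the tree in $A_i$ to the tree in $B_j$ that meets them only at its ends. We obtain a plane graph, and contracting the six trees turns it into $K_{3,3}$. This is impossible, so the claim holds.

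Thus any three words $u$ have at most two common neighbors. If $d_v$ is the degree of $v$, then $\sum_v\binom{d_v}3\le2\binom{N_k}3\le N_k^3$. Since $d\le2+\binom d3$ for every integer $d\ge0$, there are at most $2N_l+N_k^3$ edges. Summing over $a,b,c$ finishes the proof.
\end{proof}

Call $ucv$, with $|u|=|v|$, a \emph{boundary word} if $U_c(u)\cap V_c(v)$ is not relatively compact in $P_c$.

\begin{lemma}\label{lem:boundary}
There are at most $4(\#\cA)N_n$ boundary words of length $2n+1$.
\end{lemma}

\begin{proof}
Fix $c$ and identify $P_c$ with the plane. For each boundary word $ucv$ of length $2n+1$, choose $z_{uv}\in U_c(u)\cap V_c(v)$. For each $u$, join all the points $z_{uv}$ by finitely many paths in $U_c(u)$. For each $v$, do the same in $V_c(v)$. Take a closed disc $\Delta$ containing all these points and paths in its interior. The set $U_c(u)\cap V_c(v)$ is open, connected and unbounded, so it contains a path in $\Delta$ from $z_{uv}$ to a point $y_{uv}\in\partial\Delta$. The points $y_{uv}$ are distinct.

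List these points in order around $\partial\Delta$. Points with the same label $u$ are joined by paths in $U_c(u)\cap\Delta$, and disjoint paths in a disc cannot have interlaced ends. Hence the list of first labels has no subsequence $u,u',u,u'$ with $u\ne u'$. A list on at most $N_n$ symbols with this property changes symbol at most $2N_n-2$ times~\cite{DS}. The same applies to the second labels. At least one label changes at each step, so there are at most $4N_n$ points.
\end{proof}

\begin{lemma}\label{lem:typical}
Let $\mu$ be an ergodic MME of $\Sigma$.
\begin{enumerate}
\item[(i)] For almost every $x$ there is $R\ge2$ such that no boundary word of length at least $R$ occurs in $x$ on an interval containing $-1$ or $0$.
\item[(ii)] For almost every $x$, the fiber $\pi^{-1}(x)$ is a continuum.
\item[(iii)] Let $\gamma\subseteq P_c$ be homeomorphic to an interval and meet each $U_c(u)$ and each $V_c(v)$ in a connected or empty set. Then $\pi^{-1}(x)\cap\gamma=\varnothing$ for almost every $x$.
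\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{lem:boundary} and~\eqref{eq:growth}, boundary words have growth rate at most $h/2$. Apply Lemma~\ref{lem:WZ}(i) to $x$ and to $\sigma^{-1}x$.

(ii) Almost surely, (i) holds for every shift of $x$. Then $C_n(x)$ is relatively compact in $P_{x_0}$ for large $n$, so $K(x)=\bigcap_n\overline{C_n(x)}$ is a continuum in $P_{x_0}$. The same holds for each shift of $x$. We have $TC_{n+1}(x)\subseteq C_n(\sigma x)$ and $C_{n+1}(\sigma x)\subseteq TC_n(x)$, so continuity and compactness give $TK(x)=K(\sigma x)$. Iterating in both directions shows that $K(x)\subseteq\pi^{-1}(x)$. The reverse inclusion is clear.

(iii) For $|u|=|v|=n$, the sets $U_c(u)$ and the sets $V_c(v)$ trace on $\gamma$ two families of at most $N_n$ disjoint intervals. At most $2N_n$ pairs of these intervals meet. The corresponding words $ucv$ have growth rate at most $h/2$, and they cover $x$ at every scale if $\pi^{-1}(x)$ meets $\gamma$. Apply Lemma~\ref{lem:WZ}(i).
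\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Apply Lemma~\ref{lem:forbidden} with $k=\lfloor(n-3)/4\rfloor$ and $l=n-3-k$. By~\eqref{eq:growth}, the growth rate of $\cF$ is at most $3h/4$. The other assertions follow from Lemmas~\ref{lem:WZ}(ii) and~\ref{lem:typical}(ii).
\end{proof}

\begin{example}
Injectivity and the dimension are both essential. The product of the doubling map with an irrational exchange of two intervals is a noninjective planar map with convex cells. Its coding is the product of a full shift and a Sturmian shift, whose MME is not Bernoulli up to a finite period. Replacing the doubling map by the baker's map gives an injective example in dimension three.
\end{example}

\section{The mixing case}\label{sec:mixing}

For invariant measures $\mu,\nu$ on a subshift $\Sigma$, write $\mu\to\nu$ if there is a word $w$ with
\[
 (\mu\times\nu)\{(x,y):\ x_{(-\infty,0)}\,w\,y_{[0,\infty)}\in\Sigma\}>0.
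\]

\begin{lemma}\label{lem:gluing}
Let $\Sigma$ be a subshift with $h=\htop(\Sigma)>0$ and $\hG(\Sigma)<h$. If $\mu,\nu$ are mixing MMEs with $\mu\to\nu$ and $\nu\to\mu$, then $\mu=\nu$.
\end{lemma}

\begin{proof}
Put $\rho=\mu\times\nu$ and $\tau=\sigma\times\sigma$. Then $\rho$ is a mixing MME of $\Sigma\times\Sigma$. There are words $w,w'$ for which
\[
 E=\{(x,y):x_{(-\infty,0)}wy_{[0,\infty)}\in\Sigma\},\qquad
 E'=\{(x,y):y_{(-\infty,0)}w'x_{[0,\infty)}\in\Sigma\}
\]
have positive measure. Let $K=|w|+|w'|$. By mixing, we can fix $L\ge K$ such that
\[
 G_1=E\cap\tau^{-L}E',\qquad
 G_2=(\sigma^K\times\mathrm{id})^{-1}E'\cap\tau^{-L}(\mathrm{id}\times\sigma^K)^{-1}E
\]
have positive measure. Then $\rho(G_1\cap\tau^{-n}G_2)$ tends to some $c>0$. For $n\ge L$, define $\Psi_n(x,y)=(x',y')$ by
\[
 x'=x_{(-\infty,0)}\,w\,y_{[0,n)}\,w'\,x_{[n+K,\infty)},\qquad
 y'=y_{(-\infty,L)}\,w'\,x_{[L,L+n)}\,w\,y_{[L+n+K,\infty)},
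\]
where the two outer parts of each sequence keep their positions. Let $H_n$ be the set of $(x,y)\in G_1\cap\tau^{-n}G_2$ with $x',y'\in\Sigma$.

We first show that $\rho(H_n)\to c$. Choose $0<s<h$ and a generating set $\cF$ with $\#\cF_j=O(e^{sj})$. Suppose that $(x,y)\in G_1\cap\tau^{-n}G_2$ and $x'\notin\Sigma$. Then some $f\in\cF$ occurs in $x'$ on an interval $I$. The sequences $x_{(-\infty,0)}wy_{[0,\infty)}$ and $y_{(-\infty,n)}w'x_{[n+K,\infty)}$ lie in $\Sigma$, so $I$ contains the whole inserted block $y_{[0,n)}$.

Let $J=I\cup[0,n+K)$ and $j=|J|\ge n$. The restriction of $(x,y)$ to $J$ is determined by the positions of $I$ and $J$, the word $f$, the word $x_{[0,n+K)}$, and the two parts of $y$ in $J\setminus[0,n)$. The last three words occur in $\Sigma$ and have total length $j+K$. Fix $t\in(s+h,2h)$. For large $n$, there are therefore at most $e^{tj}$ possible restrictions of each length $j\ge n$. They cover $(x,y)$ at scale $n$. By Lemma~\ref{lem:WZ}(i) for $\Sigma\times\Sigma$, this event has measure tending to zero. The same argument, shifted by $L$, applies to $y'$. Hence $\rho(H_n)\to c$.

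The map $\Psi_n$ replaces the block on $[0,L+n+K)$ by a function of that block. The old block is determined by the new one together with $x_{[0,L)}$ and $y_{[n,L+n+K)}$. Apply Lemma~\ref{lem:WZ}(iii) in $\Sigma\times\Sigma$, which is allowed by Lemma~\ref{lem:WZ}(iv), and sum over old blocks. This gives
\begin{equation}\label{eq:exchange}
 \rho(\Psi_nH)\ge(\#\cA)^{-2L-K}\rho(H)\qquad\text{for every Borel set }H\subseteq H_n.
\end{equation}

Suppose that $\mu\ne\nu$. Choose a word whose cylinder has $\mu$- and $\nu$-measures differing by $2\varepsilon>0$. Let $H\subseteq H_n$ consist of the pairs for which the frequency of this word in $y_{[0,n)}$ is within $\varepsilon$ of its $\nu$-measure. By the ergodic theorem, $\rho(H)\to c$. On $\Psi_nH$, the block $x'_{[|w|,|w|+n)}$ has this same frequency, so the ergodic theorem for $\mu$ gives $\rho(\Psi_nH)\to0$. This contradicts~\eqref{eq:exchange}.
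\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
We also write $T$ for the homeomorphism of the sphere. By Baire's theorem, $X$ is dense. Let $p$ be a common multiple of the periods of the ergodic MMEs. Their cyclic components are mixing for $\sigma^p$. It suffices to prove that any two such components $\mu,\nu$ are equal, since then there is one ergodic MME and its period is one. Suppose that $\mu\ne\nu$.

Grouping letters into blocks of length $p$ identifies $(\Sigma,\sigma^p)$ with a subshift $\Sigma'$ of entropy $ph$, for which $\mu$ and $\nu$ are mixing MMEs. Padding forbidden words to whole blocks shows that $\hG(\Sigma')\le\frac34ph$. By Lemma~\ref{lem:gluing} and symmetry, we reach a contradiction once we prove $\mu\to\nu$ in $\Sigma'$. Below, $R$ and $n$ are multiples of $p$.

For $x\in\Sigma$, define two continua in the sphere by
\[
 W^u(x)=\bigcap_{m\ge1}\overline{T^mC(x_{[-m,0)})},\qquad
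 W^s(x)=\bigcap_{m\ge1}\overline{C(x_{[0,m)})}.
\]
Lemma~\ref{lem:typical}(i) holds almost surely for $\mu$ and $\nu$, by absolute continuity. If it holds for $x$ with constant $R$, then
\begin{equation}\label{eq:regular}
 T^kW^u(x)\subseteq P_{x_k}\quad(k\le-R),\qquad
 T^kW^s(x)\subseteq P_{x_k}\quad(k\ge R).
\end{equation}
Indeed, the relevant word $x_{[2k+1,-1]}$ or $x_{[0,2k]}$ is centered at $k$ and is not a boundary word. Its cell at time $k$ therefore has compact closure in $P_{x_k}$.

Take $(x,\tilde x)$ in the set of positive $\mu\times\mu$-measure given by Lemma~\ref{lem:WZ}(v) for $\Sigma'$. Take $(y,\tilde y)$ in the corresponding set for $\nu$. After discarding null sets, we may assume that:
\begin{itemize}
\item all four sequences satisfy~\eqref{eq:regular} with a common $R$;
\item each is generic for its measure under both $\sigma^p$ and $\sigma^{-p}$;
\item the members of each pair differ at infinitely many positive and infinitely many negative times.
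\end{itemize}
Let $Y=W^u(x)\cup W^s(x)\cup W^u(\tilde x)\cup W^s(\tilde x)$, and define $Y'$ in the same way from $y,\tilde y$.

\begin{claim}\label{cl:meet}
For all large $n$, the sets $T^nY$ and $Y'$ meet.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:meet}]
The sequences $x,\tilde x$ and their two splices lie in $\Sigma$. By compactness, each of $W^u(x),W^u(\tilde x)$ meets each of $W^s(x),W^s(\tilde x)$. By~\eqref{eq:regular}, the two sets $W^u$ are disjoint, and so are the two sets $W^s$. Thus $Y$ is the union of the continua $W^u(x)\cup W^s(x)$ and $W^u(\tilde x)\cup W^s(\tilde x)$, whose intersection is nonempty and disconnected. By Janiszewski's theorem~\cite[\S61]{Ku}, such a union separates the sphere. Likewise, $Y'$ is a continuum that separates the sphere.

Choose distinct components $O_1,O_2$ of the complement of $Y$, and distinct components $O_1',O_2'$ of the complement of $Y'$. By mixing, $T^nO_i$ meets $O_j'$ for all $i,j$ once $n$ is large. If $Y'$ missed $T^nY$, then, being connected, it would miss some $T^nO_i$. That connected set could not meet both $O_1'$ and $O_2'$.
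\end{proof}

\begin{claim}\label{cl:join}
There are $\xi\in\{x,\tilde x\}$, $\eta\in\{y,\tilde y\}$ and a word $w$, of length divisible by $p$, such that $\xi_{(-\infty,-R)}\,w\,\eta_{[R,\infty)}\in\Sigma$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:join}]
Let $\xi\in\{x,\tilde x\}$ and $\eta\in\{y,\tilde y\}$. If $T^nW^u(\xi)$ meets $W^u(\eta)$, or $T^nW^s(\xi)$ meets $W^s(\eta)$, then by~\eqref{eq:regular} the sequences $\sigma^n\xi$ and $\eta$ share an infinite tail. If $T^nW^s(\xi)$ meets $W^u(\eta)$, then $\xi_{[R,n-R)}=\eta_{[R-n,-R)}$. Since $\xi$ and $\eta$ are generic for different measures, none of this happens for large $n$.

By Claim~\ref{cl:meet}, there is thus a point $z\in T^nW^u(\xi)\cap W^s(\eta)$ for some $n,\xi,\eta$. For each $m$, the conditions
\[
 T^{k-n}z'\in P_{\xi_k}\quad(-m\le k<-R),\qquad T^kz'\in P_{\eta_k}\quad(R\le k<m)
\]
define an open neighborhood of $z$, which contains a point of $X$. Hence $\xi_{[-m,-R)}\,w\,\eta_{[R,m)}\in\cW$ for some word $w$ of length $n+2R$. One word $w$ occurs for infinitely many $m$, and it proves the claim.
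\end{proof}

Claim~\ref{cl:join} holds for a set of quadruples of positive $\mu\times\mu\times\nu\times\nu$-measure, and there are countably many choices of $(R,w)$. For one of these choices, the pairs $(\xi,\eta)$ with $\xi_{(-\infty,-R)}w\eta_{[R,\infty)}\in\Sigma$ have positive $\mu\times\nu$-measure. Both measures are $\sigma^p$-invariant, so $\mu\to\nu$ in $\Sigma'$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The stadium}
A \emph{shear} is a map $(\theta,q)\mapsto(\theta+f(q),q)$ or $(\theta,q)\mapsto(\theta,q+f(\theta))$, where $f$ is continuous and nondecreasing on an interval.

\begin{lemma}\label{lem:shear}
Let $R_0,\dots,R_m$ be products of two open intervals, and let $S_k$ be a shear defined on $R_k$ for $k<m$. The set of \emph{chains} $(z_k)\in\prod_kR_k$ with $z_{k+1}=S_kz_k$ is path connected or empty.
\end{lemma}

\begin{proof}
Call a path \emph{rising} if its two coordinates are weakly monotone in the same sense, and \emph{falling} if they are weakly monotone in opposite senses. Such a path with both ends in $R_k$ stays in $R_k$. Shears preserve rising paths, and their inverses preserve falling paths.

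Given chains $z,z'$, let $d_k$ be the product of the two coordinates of $z'_k-z_k$. If $d_0\ge0$, push the segment from $z_0$ to $z_0'$ forward. If $d_m\le0$, pull the segment from $z_m$ to $z_m'$ back. In either case we get a path of chains.

Otherwise $d_k<0\le d_{k+1}$ for some $k$. By symmetry, assume that $S_k(\theta,q)=(\theta,q+f(\theta))$, $z_k=(\theta_0,q_0)$ and $z_k'=(\theta_1,q_1)$, with $\theta_0<\theta_1$. Then $f(\theta_1)-f(\theta_0)\ge q_0-q_1>0$. The path
\[
 q=q_0-(q_0-q_1)\,\frac{f(\theta)-f(\theta_0)}{f(\theta_1)-f(\theta_0)},\qquad\theta_0\le\theta\le\theta_1,
\]
is falling, and its image under $S_k$ is rising. Pull the former back and push the latter forward.
\end{proof}

For $\ell>0$, the stadium $Q$ is the set of points within distance $1$ of $[-\ell,\ell]\times\{0\}$. Its four \emph{walls} are two open half circles and two open flat sides. The billiard map $T$ is a homeomorphism of the open annulus $M$ of directed chords through the interior of $Q$. Adding the two ends of $M$ extends $T$ to the sphere. The Liouville measure has full support and positive entropy, and is mixing~\cite{Bun,CM}. In particular, $T$ is topologically mixing.

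Label a chord by its initial and final walls. If both are the same half circle, also record whether the chord advances clockwise or counterclockwise along it. This defines sixteen open sets $P_a$ with dense union. In terms of the two endpoints, each is an open rectangle or triangle.

\begin{proposition}\label{prop:stadium}
The stadium has connected cells. If $x\in\Sigma$ visits each half circle at infinitely many positive and infinitely many negative times, then $M\cap\bigcap_n\overline{C_n(x)}$ has at most one point.
\end{proposition}

\begin{proof}
Unfold trajectories across the flat sides. They become broken lines in $\bigcup_j(Q+(0,2j))$, with vertices on half circles centered at points $(\pm\ell,2j)$. A word determines which half circles are hit. If it involves only flat sides, its cell is parametrized by the first and last collision points and is a rectangle. We show that every other nonempty cell is parametrized by a set of chains as in Lemma~\ref{lem:shear}.

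Fix a point $c$, the \emph{pivot}. Describe the directed line through $z$ with direction $v=(\cos\theta,\sin\theta)$ by $\theta$ and $q=\det(c-z,v)$. Thus $q>0$ when $c$ lies to its right. Moving the pivot by a vector $e$ adds $\det(e,v)$ to $q$. The derivative of this term in $\theta$ is $e\cdot v$, so the move is a shear on any interval of directions where $e\cdot v>0$.

Reflection inside the unit circle centered at the pivot is the composition of two shears:
\[
 (\theta,q)\mapsto(\alpha,q)\mapsto(\alpha+\pi+\arcsin q,\,q),\qquad\alpha=\theta+\arcsin q,\quad|q|<1.
\]
Here $\alpha$ is the polar angle of the collision point. That point is on the prescribed half circle when $\alpha$ lies in a prescribed interval of length $\pi$, modulo $2\pi$. Between two collisions with half circles, there are three cases.

\smallskip
\textbf{Case 1.} The same half circle is hit twice. The pivot stays fixed, and the polar angle increases by an amount in $(0,2\pi)$. The recorded orientation says whether it stays in the same interval or passes to its translate by $2\pi$. No other condition is needed.

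\smallskip
In the remaining cases the trajectory crosses the table. By symmetry, let it go from the center $(-\ell,0)$ to the center $(\ell,2k)$, with $k\ge0$. If the first polar angle lies in $(\pi/2,3\pi/2)$, then the direction lies in $(\pi,3\pi)$, hence in $(3\pi/2,5\pi/2)$. The next polar angle lies in this last interval for the same reason. So the real intervals containing the angles are determined by the word.

\smallskip
\textbf{Case 2.} $k=0$. Require $\cos\theta>0$ and move the pivot by $(2\ell,0)$. By convexity, any segment between the two half circles is a chord of $Q$.

\smallskip
\textbf{Case 3.} $k\ge1$. Require $\cos\theta>0$ and $\sin\theta>0$, and move the pivot along
\[
 (-\ell,0)\to A=(-\ell,1)\to B=(\ell,2k-1)\to(\ell,2k).
\]
Each move has $e\cdot v>0$. Require $q<0$ at $A$ and $q>0$ at $B$. These conditions say exactly that the line crosses the heights $1,3,\dots,2k-1$ within the unfolded flat sides.

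\smallskip
If the word begins or ends with $k$ flat collisions, use Case~3 and start the chain at $A$ or stop it at $B$, respectively. If it begins or ends on a half circle, start or stop at the corresponding pair $(\alpha,q)$. Every condition restricts one coordinate to an open interval, and the chains correspond continuously to the orbit segments in the cell. By Lemma~\ref{lem:shear}, the cell is connected.

For the second assertion, take two points of the intersection. Passing to limits gives two bi-infinite chains for the same shears, lying in the closed rectangles. Let $(\delta\theta,\delta q)$ be their difference at some step. Suppose that $\delta\theta\,\delta q\ge0$; the other case is the same in reversed time. At later steps, $|\delta\theta|$ and $|\delta q|$ never decrease. Each reflection increases $|\delta\theta|$ by at least $|\delta q|$, whereas polar angles always differ by at most $\pi$. Hence $\delta q=0$ at all these steps. The shears in Cases~2 and~3 have strictly increasing $f$, so $\delta\theta=0$ as well. Thus the chains, and the two points, coincide.
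\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stadium}]
The set $Z=\{(x,z):x\in\Sigma,\ z\in\bigcap_n\overline{C_n(x)}\}$ is compact and invariant under $\sigma\times T$. It projects onto the sphere, since $X$ is dense. An ergodic $T$-invariant measure $m$ on $M$ therefore lifts to an ergodic measure on $Z$. Let $\mu$ be its marginal on $\Sigma$.

If $\mu$-almost every sequence visits both half circles, then Proposition~\ref{prop:stadium} and recurrence show that $z$ is almost surely a function of $x$. So $m$ is a factor of $\mu$, and $h_m(T)\le h_\mu(\sigma)\le\htop(\Sigma)$. Otherwise, almost every sequence stays on the flat sides or stays on one half circle. An orbit confined to the closed flat sides, or to one closed half circle, is a vertical orbit of period two. In that case $h_m(T)=0$.

Applied to the ergodic Liouville measure, this gives $\htop(\Sigma)>0$. By Theorem~\ref{thm:unique}, $\Sigma$ has a unique MME $\mu_0$, which is Bernoulli. Having positive entropy, it visits both half circles. By Lemma~\ref{lem:typical}(ii) and Proposition~\ref{prop:stadium}, the fiber $\pi^{-1}(x)$ is a single point for $\mu_0$-almost every $x$. Hence $\mu_0$ lifts isomorphically to a $T$-invariant measure $m_0$ of entropy $\htop(\Sigma)$.

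If an ergodic measure $m$ has this entropy, then $\mu=\mu_0$ above, and therefore $m=m_0$. Ergodic decomposition completes the proof.
\end{proof}

\subsection{Piecewise affine maps}
Let $T$ have connected cells, and consider two conditions.
\begin{enumerate}
\item[(a)] Every invariant probability measure $m$ on $X$ satisfies $h_m(T)=h_{\pi_*m}(\sigma)$.
\item[(b)] If $\htop(\Sigma)>0$, then for every ergodic MME of $\Sigma$ almost every fiber of $\pi$ is a point.
\end{enumerate}
Suppose that both hold and that some $m$ has positive entropy. By (a), $\htop(\Sigma)$ is positive and bounds all entropies on $X$. By (b), each ergodic MME of $\Sigma$ has exactly one invariant lift, which is isomorphic to it. So the conclusion of Theorem~\ref{thm:finite} holds on $X$, by Theorem~\ref{thm:gap}.

\begin{proof}[Proof of Theorem~\ref{thm:finite}(i)]
The cells, and the sets $U_c(u)$ and $V_c(v)$, are convex. Refine the partition by finitely many lines. This cuts a cell of length $n$ by $O(n)$ lines, hence into $O(n^2)$ pieces, so the entropy of $m$ with respect to the partition does not change. Such refinements generate the Borel $\sigma$-algebra, which proves (a).

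By Lemma~\ref{lem:typical}(ii) and (iii), almost every fiber is a continuum that misses all horizontal and vertical lines with rational coordinate. This proves (b).
\end{proof}

\subsection{Semi-dispersing billiards}
A \emph{semi-dispersing table} is a compact connected domain $Q$, in the plane or a flat torus, bounded by finitely many disjoint Jordan curves. Each curve is a finite union of $C^1$ arcs, the \emph{walls}, which are straight or bulge convexly into $Q$. Walls may meet at any angle, including zero. On the torus we assume bounded free paths and draw all figures in the covering plane. A \emph{chord} is a directed segment through the interior of $Q$ that meets open walls transversally at both ends. We consider the orbits made of chords.

Subdivide the walls so that the normal turns by less than $\pi/2$ along each. Every wall then lies behind all its tangent lines. Also fix four open quadrants of directions. The \emph{type} of a chord consists of its quadrant, its two walls, and its homotopy class as a path in $Q$ between these walls. There are finitely many types, since chords have bounded length. Let $P_a$ be the set of chords of type $a$, an open subset of the surface of outgoing unit vectors.

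Parametrize each wall by $r$, increasing to the left when one looks into $Q$. The angle $\beta(r)$ of the normal is then nondecreasing. At a collision, let $\theta$ be the outgoing direction and $\vartheta$ the reversed incoming direction, both within $\pi/2$ of $\beta(r)$. Thus
\[
 \theta+\vartheta=2\beta(r).
\]
A continuous family of rays leaving a wall transversally is \emph{diverging} if $r$ and the direction are weakly monotone in the same sense. We use three elementary facts.

\smallskip
(A) Suppose that a point $z$ lies strictly in front of the tangent lines at two points of a wall. Each intermediate normal is a nonnegative combination of the two given ones, so $z$ lies strictly in front of every intermediate tangent line. The direction from the wall to $z$ therefore decreases strictly with $r$. In particular, distinct rays of a diverging family meet at most in a common origin.

\smallskip
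(B) Two distinct chords of the same type, with the wall arcs between their ends, form a loop that is contractible in $Q$. So every region around which this loop winds lies in $Q$.

If the chords do not cross, the loop bounds a disc $D\subseteq Q$, on the table side of both arcs. The differences of $r$ at the initial and final walls then have weakly opposite signs.

If the chords cross at $z$, then by (A) the loop bounds two opposite sectors, star-shaped about $z$. Rotating one chord about $z$ into the other gives chords of the same type. By (A) and the reflection law, their forward continuations form a diverging family, and so do their backward continuations.

\smallskip
(C) Suppose that the two extreme rays of a diverging family give chords of the same type. Then all its rays give chords of this type, and the reflected family is diverging, with $r$ moving in the opposite sense.

Indeed, an intermediate ray enters the disc $D$ of (B). By (A) it meets neither extreme chord after its origin, and it cannot return to the initial wall. So it leaves $\overline D$ across the final wall. Its first contact with that wall is transversal, since a line tangent to a wall never crosses it. Suppose that $r$ and $\theta$ are nondecreasing. By (A) and (B), the final parameter $r'$ is nonincreasing. The reflected direction is $2\beta(r')-\theta$ plus a constant, so it is nonincreasing too.

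\smallskip
By time reversal, (C) also applies to backward rays.

\begin{proposition}\label{prop:dispersing}
The sets $P_a$ are homeomorphic to the plane, and the cells are connected. Moreover, take two orbit segments in one cell, with collision parameters $r_k$ and $r_k'$.
\begin{enumerate}
\item[(i)] The sequence $(-1)^k(r_k'-r_k)$ changes sign at most once.
\item[(ii)] If $r_k=r_k'$, the segments are joined in the cell by a path along which $r_k$ is constant.
\end{enumerate}
\end{proposition}

\begin{proof}
Number the collisions $0,\dots,n$, and write $\delta$ for differences between the two segments. Put $e_k^+=\delta r_k\,\delta\theta_k$ for $k<n$ and $e_k^-=\delta r_k\,\delta\vartheta_k$ for $k>0$. Put $e_n^+=e_0^-=0$.

Suppose first that $e_k^+\ge0$ and $e_k^-\ge0$ for some $k$. Interpolate $r_k$ linearly. Take $\theta_k$ to be an affine function of $\beta(r_k)$, or interpolate it linearly if $\beta(r_k)$ is constant. Then $\theta_k$, $\vartheta_k$ and $\theta_k-\beta(r_k)$ are monotone along the path. So the rays stay transversal, and they form diverging families in each time direction in which the segments continue. Repeated use of (C) shows that the whole path lies in the cell. This case includes (ii).

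Otherwise $e_0^+<0$, and we take the largest $k$ with $e_k^+<0$. Then $e_{k+1}^-<0$. The two chords starting at collision $k$ have directions in one quadrant, so $\delta\vartheta_{k+1}=\delta\theta_k$. Hence $\delta r_k\,\delta r_{k+1}>0$, and by (B) these chords cross. Rotate one into the other and apply (C) in both time directions. Again we obtain a path in the cell.

In both cases, (C) shows that $(-1)^j\delta r_j$ has constant weak sign on each side of the place where the path was constructed. This proves (i). Finally, $P_a$ is a connected open set in the $(r,\theta)$-plane whose vertical sections are intervals, by (ii). It is therefore homeomorphic to the plane.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}(ii)]
We verify conditions (a) and (b). Fix a cell of length $n$ and thresholds $t_0,\dots,t_n$. Record for each orbit segment in the cell the set of $k$ with $(-1)^kr_k>t_k$. By Proposition~\ref{prop:dispersing}(i), the patterns $101$ and $010$ cannot both occur on the same three indices. Sauer's lemma~\cite{Sau} says that a family of subsets of $\{0,\dots,n\}$ which shatters no triple has $O(n^2)$ members. Cutting the walls at finitely many further points thus splits each cell into polynomially many pieces. A chord is determined by its type and its endpoints, so (a) follows as in the affine case.

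By Proposition~\ref{prop:dispersing}(ii), Lemma~\ref{lem:typical}(iii) applies to the vertical sections of each $P_c$. Using it for all rational values of $r$, we find that $r$ is constant on the continua $\pi^{-1}(x)$ and $\pi^{-1}(\sigma x)$ for almost every $x$. This proves (b).

It remains to account for the artificial cuts. Let $h^*>0$ be the supremum of the entropies of all invariant measures. Take a sequence of measures with entropies tending to $h^*$, together with any countable family of ergodic measures of entropy $h^*$. We can choose the subdivision points and the quadrants so that the cuts are null for all these measures, which are then carried by $X$. By what we have proved, $h^*$ is finite and attained, and the chosen family is finite. Its members are Bernoulli up to a finite period. Since the family was arbitrary, the theorem follows.
\end{proof}

\begin{remark}
The results concern collision maps; we have not treated billiard flows. We have not proved uniqueness in Theorem~\ref{thm:finite}(ii), because Claim~\ref{cl:meet} uses continuity across the singularities. We also do not know the optimal constant in Theorem~\ref{thm:gap}.
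\end{remark}

\begin{thebibliography}{99}

\bibitem{BC} A.~B\"acker and N.~Chernov, \emph{Generating partitions for two-dimensional hyperbolic maps}, Nonlinearity \textbf{11} (1998), 79--87.

\bibitem{BD} V.~Baladi and M.~F. Demers, \emph{On the measure of maximal entropy for finite horizon Sinai billiard maps}, J. Amer. Math. Soc. \textbf{33} (2020), 381--449.

\bibitem{Bun} L.~A. Bunimovich, \emph{On the ergodic properties of nowhere dispersing billiards}, Comm. Math. Phys. \textbf{65} (1979), 295--312.

\bibitem{Bu05} J.~Buzzi, \emph{Subshifts of quasi-finite type}, Invent. Math. \textbf{159} (2005), 369--406.

\bibitem{Bu09} J.~Buzzi, \emph{Maximal entropy measures for piecewise affine surface homeomorphisms}, Ergodic Theory Dynam. Systems \textbf{29} (2009), 1723--1763.

\bibitem{BCS} J.~Buzzi, S.~Crovisier, and O.~Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. \textbf{195} (2022), 421--508.

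\bibitem{CM} N.~Chernov and R.~Markarian, \emph{Chaotic Billiards}, Amer. Math. Soc., 2006.

\bibitem{CT} J.~\v{C}in\v{c} and S.~Troubetzkoy, \emph{An upper bound on topological entropy of the Bunimovich stadium billiard map}, J. Stat. Phys. \textbf{190} (2023).

\bibitem{CD} V.~Climenhaga and J.~Day, \emph{Every finite horizon Sinai billiard map has a unique measure of maximal entropy}, arXiv:2604.25881.

\bibitem{DP} G.~D'Alessandro and A.~Politi, \emph{Hierarchical approach to complexity with applications to dynamical systems}, Phys. Rev. Lett. \textbf{64} (1990), 1609--1612.

\bibitem{DS} H.~Davenport and A.~Schinzel, \emph{A combinatorial problem connected with differential equations}, Amer. J. Math. \textbf{87} (1965), 684--694.

\bibitem{De} M.~F. Demers, \emph{Uniqueness and exponential mixing for the measure of maximal entropy for piecewise hyperbolic maps}, Discrete Contin. Dyn. Syst. \textbf{41} (2021), 217--256.

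\bibitem{Ho} F.~Hofbauer, \emph{On intrinsic ergodicity of piecewise monotonic transformations with positive entropy I, II}, Israel J. Math. \textbf{34} (1979), 213--237; \textbf{38} (1981), 107--115.

\bibitem{KST} T.~K\H{o}v\'ari, V.~T. S\'os, and P.~Tur\'an, \emph{On a problem of K.~Zarankiewicz}, Colloq. Math. \textbf{3} (1954), 50--57.

\bibitem{Ku} K.~Kuratowski, \emph{Topology}, Vol.~II, Academic Press, 1968.

\bibitem{LM} Y.~Lima and C.~Matheus, \emph{Symbolic dynamics for non-uniformly hyperbolic surface maps with discontinuities}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018), 1--38.

\bibitem{MZ} M.~Misiurewicz and H.-K. Zhang, \emph{Topological entropy of Bunimovich stadium billiards}, Pure Appl. Funct. Anal. \textbf{6} (2021), 221--229.

\bibitem{Sa} O.~Sarig, \emph{Symbolic dynamics for surface diffeomorphisms with positive entropy}, J. Amer. Math. Soc. \textbf{26} (2013), 341--426.

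\bibitem{Sau} N.~Sauer, \emph{On the density of families of sets}, J. Combin. Theory Ser. A \textbf{13} (1972), 145--147.

\bibitem{Wo} M.~Wojtkowski, \emph{Principles for the design of billiards with nonvanishing Lyapunov exponents}, Comm. Math. Phys. \textbf{105} (1986), 391--414.

\bibitem{WZ} X.~Wu and X.~Zhang, \emph{Generating forbidden words and measures of maximal entropy for subshifts}, arXiv preprint, November 2026.

\end{thebibliography}

\end{document}
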